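\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hu}{\mathcal{H}}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\newcommand{\sh}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mix}{mix}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\noindent\rule{\textwidth}{1pt}

\smallskip
\noindent{\large\bf Phase coexistence in nearest-neighbour random fields\\
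and upper bounds for surface-order large deviations}

\medskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract:}
We consider Gibbs measures on $\Z^d$, $d\ge3$, with finitely many states and a symmetric nearest-neighbour interaction whose bond matrices are invertible. The temperature is arbitrary, and neither monotonicity nor an internal symmetry is assumed. We show that two phases are separated by a barrier of surface order unless they belong to a connected continuum of phases. In particular, if there are at most countably many phases, their relative entropies on a box grow like the boundary of the box, and the large deviations of the empirical field from one phase to another are exactly of surface order. The proof rests on a Gaussian bound for all local observables that are odd under a reflection. This bound needs no positivity of the interaction. It also shows that every periodic Gibbs measure is a mixture of extremal Gibbs measures of period two.

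\smallskip
\noindent\rule{\textwidth}{1pt}

\section{Introduction}

Large deviations of the empirical field of a Gibbs measure decay exponentially in the volume, with the specific relative entropy as rate function \cite{Com,FOrey,Oll}. This rate vanishes on all stationary Gibbs measures for the same potential \cite{LR}. At a phase transition it therefore does not say how unlikely it is to see one phase in a sample from another. F\"ollmer and Ort \cite{FOrt} proposed to rescale by the surface instead. For attractive interactions they bounded the probability of such a deviation from below in terms of a surface-order relative entropy. Brettschneider \cite{Bre} sharpened their bound in the plane, using entropies along curves in place of boxes.

These lower bounds give the true scale of the deviations only if the cost is not of smaller order, that is, if the phases are separated by a positive surface tension. We prove that in dimension $d\ge3$ such a barrier follows from the coexistence of the phases, unless they are joined by a continuum of other phases.

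\medskip\noindent{\bf Surface order.}
We call a nearest-neighbour potential on a finite state space \emph{regular} if its matrices of bond weights are symmetric and invertible. This is a generic condition on symmetric potentials. It holds at every positive temperature for the Ising, Potts, clock and Blume--Capel models, with arbitrary single-site terms. A \emph{phase} is a periodic extremal Gibbs measure. Let $V_N=[-N,N]^d\cap\Z^d$, let $R_N$ be the empirical field on $V_N$, and let $\ov P$ be the average of the shifts of a phase $P$.

Suppose that $d\ge3$ and that a regular potential has at most countably many phases. Our main result, Theorem \ref{main}, then says that any two distinct phases $P$ and $Q$ satisfy
\begin{equation}\label{intro1}
 cN^{d-1}\le H_{V_N}(Q,P)\le CN^{d-1}
\end{equation}
for large $N$. It also gives
\begin{equation}\label{intro2}
 e^{-CN^{d-1}}\le P[R_N\in A]\le e^{-cN^{d-1}}
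\end{equation}
for every open set $A$ that contains a stationary Gibbs measure and whose closure does not contain $\ov P$. The new parts are the lower bound in \eqref{intro1} and the upper bound in \eqref{intro2}. Without the countability assumption, the theorem applies to phases in different connected components of the set of phases.

We give three applications. The surface entropy of F\"ollmer and Ort is strictly positive unless the magnetizations of the phases fill an interval. A first-order transition across a gap persists under every small symmetric nearest-neighbour perturbation. The order--disorder transition of the Potts model has a surface-order barrier for every $q\ge3$ in high dimensions.

\medskip\noindent{\bf The structure of the phases.}
Two intermediate results need no assumption on the number of phases. Theorem \ref{phases} says that every periodic Gibbs measure is a mixture of phases of period two, and that for $d\ge3$ the set of phases is compact. Theorem \ref{peierls} is a converse to the Peierls argument. For $d\ge3$, the blocks of a large fixed size on which the configuration resembles no single phase satisfy a Peierls bound, under every periodic Gibbs measure.

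\medskip\noindent{\bf About the proofs.}
There are three steps.

\emph{(i) Odd observables.} The transfer matrix $T$ of a regular potential is invertible, and conjugation by $T$ maps local operators to local operators. A local observable can therefore be represented by a local operator on a single hyperplane. If the observable is odd under the reflection in that hyperplane, the operator is antisymmetric, and its effect on the norm is of second order. This gives a Gaussian bound for sums of odd observables (Theorem \ref{gauss}), and hence for gradients of arbitrary local observables.

\emph{(ii) Blocks.} Consider a measure whose relative entropy per site with respect to equilibrium is $o(n^{-2})$. On a fixed scale it looks like a mixture of phases. For $d\ge3$, the Gaussian bound prevents its block averages from changing much between that scale and scale $n$. So most blocks of size $n$ resemble a single phase. By the chessboard estimate, each exceptional block costs $cn^{d-2}$.

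\emph{(iii) Contours.} A passage between two components of the set of phases requires a surface of exceptional blocks. Counting these surfaces gives the theorem.

\medskip\noindent{\bf Earlier work.}
For the Ising model, upper bounds of surface order go back to Schonmann \cite{Sch} and Pisztora \cite{Pis}. The exact rate is given by the Wulff construction \cite{DKS,Iof,Bod,CP}. Positivity of the Ising surface tension for all $\beta>\beta_c$ is due to Lebowitz and Pfister \cite{LP}. Their method rests on correlation inequalities for spin-flip symmetric ferromagnets. It has been carried over to the $\varphi^4$ model \cite{GPPS}; see \cite{GKPPS} for further real-valued spin models. Other results use a small parameter, such as low temperature \cite{PS} or a large number of states \cite{KS}, or they use planar duality \cite{DST}. We know of no earlier result that derives the barrier from coexistence for a general class of interactions.

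Gaussian domination was introduced by Fr\"ohlich, Simon and Spencer \cite{FSS}. Their bound and its extensions \cite{FILS} concern the spin variables of interactions of positive type. Step (i) is related to the double commutator estimate of Dyson, Lieb and Simon \cite{DLS}, with each lattice direction in turn serving as time. The infrared bound was used in \cite{ADS} to prove continuity of the Ising transition. The passage from the torus to all periodic Gibbs measures follows ideas of Biskup and Koteck\'y \cite{BK} and of Hadas and Peled \cite{HP}. Step (iii) is a standard argument of the kind found in \cite{DP}.

\medskip\noindent{\bf Limits of the result.}
Step (ii) fails for $d=2$, and we do not prove \eqref{intro1} or \eqref{intro2} in the plane. We obtain the order of the large deviations, but not the constant. We also do not decide whether a regular potential can have a continuum of phases. For that case we prove a bound of order $N^{d-2}$ (Remark \ref{capacity}).

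\medskip\noindent{\bf Outline of the paper.}
Section \ref{sec:rf} fixes the notation and collects the tools. Section \ref{sec:gauss} proves the Gaussian bound, and Section \ref{sec:phases} applies it to the set of phases. Section \ref{sec:peierls} contains the Peierls bound. The main theorem and its applications are in Section \ref{sec:upper}.

\section{Random fields and Gibbs measures}\label{sec:rf}

Let $\Upsilon$ be a finite set, $d\ge2$ and $\W=\Upsilon^{\Z^d}$. The space $\mathcal M_1(\W)$ of probability measures carries the weak topology, and $P[f]$ denotes expectation. The shifts are $(\sh_x\w)(y)=\w(x+y)$, and we write $f_x=f\circ\sh_x$. Let $\rho_l$ change the sign of the $l$th coordinate of $\Z^d$, and put $(\rho_l\w)(y)=\w(\rho_ly)$. Then
\begin{equation}\label{comm}
 \sh_x\circ\rho_l=\rho_l\circ\sh_{\rho_lx}.
\end{equation}
A function is \emph{local} if it depends on finitely many sites. The points of $2\Z^d$ are called \emph{even}. A stationary nearest-neighbour potential $U$ is given by the formal energy
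\[
 \sum_x U_0(\w(x))+\sum_x\sum_{l=1}^dU_l\big(\w(x),\w(x+e_l)\big),
\]
with real-valued functions $U_0,\dots,U_d$. The temperature is absorbed into $U$.

\begin{definition}
The potential $U$ is \emph{regular} if the \emph{bond matrices}
$K_l=\big(e^{-U_l(a,b)}\big)_{a,b\in\Upsilon}$, $1\le l\le d$, are symmetric and invertible.
\end{definition}

For example, let $U_l(a,b)=-J\,s(a)\cdot s(b)$ with $J>0$ and an injective map $s$ into a Euclidean space. Up to diagonal factors, $K_l$ is a Gaussian kernel at distinct points, so it is positive definite. The antiferromagnetic Potts model is regular too, although its bond matrix is indefinite.

From now on $U$ is regular. A measure is \emph{periodic} if it is invariant under the shifts in $k\Z^d$ for some $k\in\N$. We denote by $\E$ the set of \emph{phases}, that is, of periodic extremal Gibbs measures for $U$. We use the following facts from \cite[Chapters 7 and 14]{Geo}. Every Gibbs measure has a unique decomposition into extremal ones. Extremal Gibbs measures are tail-trivial. Consequently a phase is mixing, and it is ergodic under every sublattice $k\Z^d$ that preserves it.

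Let $\pi_L$ be the Gibbs distribution on the torus $\T_L=(\Z/L\Z)^d$. Identify $\T_L$ with a cube $\Lambda$ of side $L$. Changing the boundary condition changes the energy by $O(L^{d-1})$. Hence the marginal on $\Lambda$ of any Gibbs measure $P$ satisfies
\begin{equation}\label{density}
 e^{-CL^{d-1}}\pi_L\le P_\Lambda\le e^{CL^{d-1}}\pi_L .
\end{equation}
We write $H(Q,P)$ for relative entropy and $H_V(Q,P)=H(Q_V,P_V)$. We shall use the entropy inequality
\begin{equation}\label{entropy}
 Q[X]\le H(Q,P)+\log P[e^X].
\end{equation}

Since the bond matrices are symmetric, $\pi_L$ is reflection positive with respect to hyperplanes through sites when $L$ is even. It therefore satisfies the \emph{chessboard estimate} \cite{FILS}, \cite[Chapter 10]{FV}, which we use in the following form. Tile $\T_L$ by closed cubes of side $R$ with integer corners, where $L/R$ is even. Let $E$ be an event depending on the sites of one cube, and carry it to an event $E_B$ on each cube $B$ by reflections in the faces. Then every family $\mathcal J$ of cubes satisfies
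\begin{equation}\label{chess}
 \pi_L\Big[\bigcap_{B\in\mathcal J}E_B\Big]\le\pi_L\Big[\bigcap_{\text{all }B}E_B\Big]^{|\mathcal J|(R/L)^d}.
\end{equation}

Multiplicative bounds on the torus pass to every periodic Gibbs measure.

\begin{lemma}\label{transfer}
Let $P$ be a Gibbs measure invariant under $k\Z^d$, let $\Phi\ge0$ be local, and let $\kappa\ge0$. Suppose that, for arbitrarily large multiples $L$ of $k$,
\[
 \pi_L\Big[\prod_{x\in I}\Phi_x\Big]\le\kappa^{|I|}\qquad\text{for all }I\subset k\Z^d/L\Z^d .
\]
Then $P[\Phi]\le\kappa$.
\end{lemma}

\begin{proof}
For $t>0$ put $\Psi=\sum_x\log(1+t\Phi_x)$, where $x$ runs through $k\Z^d/L\Z^d$. Expanding the product gives $\pi_L[e^\Psi]\le(1+t\kappa)^{(L/k)^d}$. By Jensen's inequality and \eqref{density},
\[
 P_\Lambda[\Psi]\le CL^{d-1}+(L/k)^d\log(1+t\kappa).
\]
All but $O(L^{d-1})$ terms of $\Psi$ have expectation $P[\log(1+t\Phi)]$. Letting $L\to\infty$ we get $P[\log(1+t\Phi)]\le\log(1+t\kappa)$. Now divide by $t$ and let $t\downarrow0$.
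\end{proof}

\section{A Gaussian bound for odd observables}\label{sec:gauss}

A local function $f$ is \emph{odd} if $f\circ\rho_l=-f$ for some $l$. By symmetry of the setting it is enough to treat $l=d$.

Let $\Pi=(\Z/L\Z)^{d-1}$ be a horizontal layer of the torus. We work on the Euclidean space $\bigotimes_{y\in\Pi}\R^\Upsilon$, whose basis vectors are the configurations on $\Pi$. An operator \emph{acts on} $S\subset\Pi$ if it is the identity on the factors outside $S$. Functions of the configuration on $\Pi$ are viewed as diagonal operators, and $\|\cdot\|$ is the operator norm. Let $D$ be the product of the Boltzmann weights of the sites and bonds inside $\Pi$. The transfer matrix
\[
 T=D^{1/2}K_d^{\otimes\Pi}D^{1/2}
\]
is symmetric and invertible, and the partition function of the torus is $\tr T^L$.

Fix a power of two $m$, put $r=8m$, and let $L$ be a multiple of $r$. Let $F$ be a function of the configurations $\w^{-m},\dots,\w^m$ on $2m+1$ consecutive layers. Define
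\[
 W(F)(\xi,\eta)=\sum_{\w:\ \w^{-m}=\xi,\ \w^m=\eta}F(\w)\prod_{i=-m}^{m-1}T(\w^i,\w^{i+1}),
 \qquad \Gamma(F)=T^{-m}\,W(F)\,T^{-m}.
\]

\begin{lemma}\label{Gamma}
The linear map $\Gamma$ has the following properties.
\begin{enumerate}
\item[(i)] $\Gamma(1)=I$ and $\Gamma(F\circ\rho_d)=\Gamma(F)^{\top}$.
\item[(ii)] If $F$ depends only on $(y,0)+V_m$, then $\|\Gamma(F)\|\le C\|F\|_\infty$, with $C$ independent of $L$.
\item[(iii)] If $F^{(y)}$ depends only on $(y,0)+V_m$ for each $y\in r\Z^{d-1}/L\Z^{d-1}$, then
$\Gamma\big(\prod_yF^{(y)}\big)=\prod_y\Gamma(F^{(y)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $W(1)=T^{2m}$ and $T$ is symmetric.

Let $O$ act on $S$. The matrix $D^{1/2}$ is a product of commuting invertible factors, each acting on a site or a bond. Those that do not meet $S$ cancel in $D^{\pm1/2}OD^{\mp1/2}$. Likewise, the factors of $K_d^{\otimes\Pi}$ outside the support cancel under conjugation. Hence $T^{\pm1}OT^{\mp1}$ acts on the sites within distance $2$ of $S$. Its norm is at most $C_0^{|S|}\|O\|$, where $C_0$ depends only on $d$, $\Upsilon$ and bounds for $U$ and $K_d^{-1}$.

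If $F=\prod_{i=-m}^m\phi_i(\w^i)$, then $W(F)=\phi_{-m}T\phi_{-m+1}T\cdots T\phi_m$, and so
\begin{equation}\label{product}
 \Gamma(F)=(T^{-m}\phi_{-m}T^{m})\,(T^{-m+1}\phi_{-m+1}T^{m-1})\cdots(T^{m}\phi_mT^{-m}).
\end{equation}
The indicator of a configuration on $(y,0)+V_m$ is such a product. For it, each factor in \eqref{product} acts on the sites within distance $3m$ of $y$ and has norm bounded independently of $L$. Expanding $F$ in indicators proves (ii).

In (iii) we may assume, by multilinearity, that each $F^{(y)}$ is an indicator. Conjugation is multiplicative, so each factor in \eqref{product} splits into a product over $y$. Operators belonging to different $y$ act on disjoint sets, because $r>6m$. They commute, and regrouping them gives (iii).
\end{proof}

\begin{thm}\label{gauss}
For every odd local function $f$ there are a constant $C_f$ and a power of two $L_f$ such that
\begin{equation}\label{GD}
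 \mu\Big[\exp\sum_xg(x)f_x\Big]\le\exp\Big(C_f\sum_xg(x)^2\Big)
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(i)] $\mu=\pi_L$, where $L$ is a multiple of $L_f$, and $g$ is any real function on $\T_L$;
\item[(ii)] $\mu$ is a periodic Gibbs measure, and $g$ is any real function of finite support.
\end{enumerate}
The constant $C_f$ can be chosen locally uniformly in the regular potential.
\end{thm}

\begin{proof}
Let $f\circ\rho_d=-f$. Choose $m$ so that $f$ depends only on $V_m$, and take $L_f=r$. By Lemma \ref{Gamma}(i) the matrix $\Gamma(f)$ is antisymmetric. Therefore
\[
 \|I+t\Gamma(f)\|^2=\|I+t^2\Gamma(f)^\top\Gamma(f)\|\le1+Ct^2\qquad(t\in\R).
\]
Applying Lemma \ref{Gamma}(ii) to $e^{tf}-1-tf$, we obtain
\begin{equation}\label{second}
 \|\Gamma(e^{tf})\|\le1+Ct^2e^{C|t|}\le e^{C't^2}\qquad(t\in\R).
\end{equation}

Suppose first that $g$ is supported on $r\Z^d/L\Z^d$, and put $p=L/r$. For $1\le j\le p$ let
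\[
 F_j=\exp\sum_yg(y,jr)f_{(y,0)} .
\]
Lemma \ref{Gamma}(iii) and \eqref{second} give $\|\Gamma(F_j)\|\le\exp\big(C'\sum_yg(y,jr)^2\big)$. The slabs of $2m+1$ layers centred at the heights $jr$ are disjoint. Hence
\[
 \tr T^L\cdot\pi_L\Big[\exp\sum_xg(x)f_x\Big]
 =\tr\prod_{j=1}^p\big(W(F_j)T^{r-2m}\big)=\tr\prod_{j=1}^p\big(\Gamma(F_j)T^r\big).
\]
The matrix $T^r$ is positive definite because $r$ is even, and its Schatten norm satisfies $\|T^r\|_p^p=\tr T^L$. By H\"older's inequality for Schatten norms, the last trace is at most $\tr T^L\prod_j\|\Gamma(F_j)\|$. This proves \eqref{GD} for such $g$. A general $g$ is a sum of $r^d$ functions supported on cosets of $r\Z^d$. Shift invariance and H\"older's inequality give (i) with $C_f=r^dC'$.

For (ii) let $\Phi=\exp\sum_xg(x)f_x$. Take a common multiple $k$ of $L_f$ and of the period of $\mu$, larger than the diameter of the support of $g$. The translates of $g$ by $k\Z^d$ have disjoint supports. So (i) gives the hypothesis of Lemma \ref{transfer} with $\kappa=\exp(C_f\sum_xg(x)^2)$.
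\end{proof}

\section{Phases}\label{sec:phases}

For a local function $f$ define the block averages
\[
 S_nf=\frac1{|V_n|}\sum_{y\in V_n}f_{2y}\qquad(n\in\N).
\]
We first compare two consecutive scales.

\begin{lemma}\label{twoscales}
Let $f$ be local and $X_n=S_nf-S_{2n}f$. There are a constant $C$ and a power of two $L_0$, depending on $f$ but not on $n$, such that
\[
 \mu\Big[\exp\sum_{x\in16n\Z^d}t_x\,X_n\circ\sh_x\Big]\le\exp\Big(Cn^{2-d}\sum_xt_x^2\Big)
\]
for all finite families of real numbers $t_x$. Here $\mu$ is any periodic Gibbs measure, or $\mu=\pi_L$ with $L$ divisible by $16n$ and $L_0$. In the second case $x$ is taken modulo $L$.
\end{lemma}

\begin{proof}
By \eqref{comm},
\begin{equation}\label{grad}
 f_{2e_l}-f=\big(f_{e_l}-f_{e_l}\circ\rho_l\big)\circ\sh_{e_l}+(f\circ\rho_l-f),
\end{equation}
so this gradient is a sum of two shifted odd functions.

Let $a$ and $b$ be the uniform distributions on $\{-n,\dots,n\}$ and $\{-2n,\dots,2n\}$. Then
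\[
 a^{\otimes d}-b^{\otimes d}=\sum_{l=1}^db^{\otimes(l-1)}\otimes(a-b)\otimes a^{\otimes(d-l)} .
\]
The partial sums of $a-b$ are bounded by $1$. Summation by parts in the $l$th coordinate gives
\[
 X_n=\sum_{l=1}^d\sum_{y\in V_{2n}}g_l(y)\,(f_{2e_l}-f)\circ\sh_{2y},\qquad|g_l|\le n^{1-d}.
\]
Thus $\sum_yg_l(y)^2\le Cn^{2-d}$. The sets $x+2V_{2n}$, $x\in16n\Z^d$, are disjoint. Insert \eqref{grad}, apply H\"older's inequality to the resulting $2d$ factors, and use Theorem \ref{gauss}.
\end{proof}

\begin{thm}\label{phases}
\begin{enumerate}
\item[(i)] Every periodic Gibbs measure is invariant under $\rho_1,\dots,\rho_d$ and under the even shifts.
\item[(ii)] Every periodic Gibbs measure is a mixture of phases.
\item[(iii)] Let $d\ge3$. For each local $f$ there is a constant $C$ such that, for all $P\in\E$, $n\in\N$ and $t\in\R$,
\[
 P\big[\exp\big(t(S_nf-P[f])\big)\big]\le\exp(Ct^2n^{2-d}).
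\]
\item[(iv)] Let $d\ge3$. Then $\E$ is compact. More generally, if regular potentials converge to $U$, every weak limit of their phases belongs to $\E$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $l$ and write $\rho=\rho_l$, $e=e_l$.

(i) Let $P$ be a periodic Gibbs measure and let $f$ be local. Theorem \ref{gauss} and Jensen's inequality give $tP[f-f\circ\rho]\le Ct^2$ for all real $t$. So $P$ is invariant under $\rho$. The same holds for the shifts of $P$. Together with \eqref{comm} this yields
\[
 P[f\circ\sh_e]=P[f\circ\rho\circ\sh_e]=P[f\circ\sh_{-e}\circ\rho]=P[f\circ\sh_{-e}].
\]

(ii) Let $P=\int\nu\,w(d\nu)$ be the extremal decomposition. By uniqueness, $w$ is invariant under the even shifts. For local $f,f'$ put
\[
 \langle f,f'\rangle=\int\nu[f]\,\nu[f']\,w(d\nu).
\]
Two non-interacting copies of the model form a model on $\Upsilon^2$ with bond matrices $K_l\otimes K_l$, which is again regular. For $z\in\Z^d$, the formula $f\otimes f'\mapsto\langle f,f'\circ\sh_z\rangle$ defines a periodic Gibbs measure of this doubled model. By (i) it is invariant under $\rho$. The cases $z=0$ and $z=e$ read
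\[
 \langle f,f'\rangle=\langle f\circ\rho,f'\circ\rho\rangle,\qquad
 \langle f,f'\circ\sh_e\rangle=\langle f\circ\rho,f'\circ\rho\circ\sh_e\rangle .
\]
Apply the first identity to the right-hand side of the second. Since $\rho\circ\sh_e\circ\rho=\sh_{-e}$, we get $\langle f,f'_e-f'_{-e}\rangle=0$ for all $f$ and $f'$. The choice $f=f'_e-f'_{-e}$ shows that $\nu[f'_e]=\nu[f'_{-e}]$ for $w$-almost every $\nu$. Countably many $f'$ determine a measure. Hence almost every $\nu$ is invariant under the even shifts.

(iii) If random variables $Y_j$ satisfy $P[e^{tY_j}]\le e^{s_j^2t^2}$ for all $t$, then by H\"older's inequality their sum satisfies the same bound with $s=\sum_js_j$. Apply this to
\[
 S_nf-S_{2^kn}f=\sum_{j<k}X_{2^jn}.
\]
Lemma \ref{twoscales} allows $s_j=C(2^jn)^{1-d/2}$, and $\sum_js_j\le C'n^{1-d/2}$ because $d\ge3$. Let $k\to\infty$ and use the ergodic theorem.

(iv) A limit $P$ of such phases is a Gibbs measure for $U$ that is invariant under the even shifts. It satisfies the bound in (iii), since the constant there is locally uniform in the potential. Hence $S_nf\to P[f]$ in probability for every local $f$. By (ii) and the ergodic theorem, almost every extremal component $\nu$ of $P$ has $\nu[f]=P[f]$. So $P$ is a phase.
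\end{proof}

\begin{rem}
Invertibility cannot simply be omitted. A stack of independent low-temperature planar Ising models has a vertical bond matrix of rank one. It has Gibbs measures of every period, since the sign of each layer can be chosen freely.
\end{rem}

\section{A Peierls bound at every temperature}\label{sec:peierls}

In the rest of the paper $d\ge3$. Let $f=(f^1,\dots,f^s)$ be a vector of local functions. We call $f$ \emph{symmetric} if composition with each $\rho_l$ permutes its components. Any finite family can be enlarged to a symmetric one. For symmetric $f$ put
\[
 M=\{P[f]\,:\,P\in\E\}\subset\R^s,\qquad\Delta_n=\dist(S_nf,M),
\]
with distances taken in the maximum norm. Note that $M$ consists of the values in the phases only, and not in their mixtures. By Theorem \ref{phases}(i), the permutations induced by the reflections fix every point of $M$. Hence $\Delta_n\circ\rho_l=\Delta_n$. Moreover,
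\begin{equation}\label{lip}
 |S_nf\circ\sh_x-S_nf|\le C|x|/n\qquad(x\in2\Z^d).
\end{equation}

\begin{definition}
Let $\delta>0$ and let $n\ge2$ be a power of two. The \emph{block} with index $b\in\Z^d$ is $B_b=(2nb+V_n)\cap2\Z^d$. We call $b$ \emph{bad} if $\Delta_n\circ\sh_x>\delta$ for some $x\in B_b$, and \emph{good} otherwise.
\end{definition}

We prepare the Peierls bound with two lemmas on measures of small relative entropy.

\begin{lemma}\label{limit}
Let $L_i\to\infty$ be even. Let $Q_i$ be probability measures on $\Upsilon^{\T_{L_i}}$, invariant under even shifts, with $H(Q_i,\pi_{L_i})=o(L_i^d)$. Then every local weak limit $Q$ of the $Q_i$ is a periodic Gibbs measure.
\end{lemma}

\begin{proof}
Let $V$ be finite, $\gamma_V$ the Gibbs kernel in $V$, and $\phi$ a local function. Put $\psi=\phi-\gamma_V\phi$. Take a cube containing $V$, its neighbours and the support of $\psi$. Choose $p_i\ge cL_i^d$ even points $x$ for which the translates of this cube are disjoint in the torus.

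Given the configuration outside $V+x$, the variable $\psi_x$ is centred under $\pi_{L_i}$ and all the other $\psi_{x'}$ are fixed. Repeated use of Hoeffding's lemma gives
\[
 \pi_{L_i}\Big[\exp\Big(t\sum_x\psi_x\Big)\Big]\le\exp\big(p_it^2\|\psi\|_\infty^2/2\big).
\]
By \eqref{entropy}, $tQ_i[\psi]\le o(1)+t^2\|\psi\|_\infty^2/2$ for every real $t$. Hence $Q[\psi]=0$, which is the defining equation of a Gibbs measure.
\end{proof}

\begin{lemma}\label{scales}
Let $\ell\le n$ be powers of two, and let $L$ be divisible by $16n$ and by the numbers $L_0$ of Lemma \ref{twoscales} for the components of $f$. If $Q$ is invariant under even shifts and $H(Q,\pi_L)\le\lambda L^d$, then
\[
 Q\big[|S_\ell f-S_nf|\big]\le C\big(\ell^{1-d/2}+n\sqrt\lambda\,\big),
\]
where $C$ depends only on $f$ and $U$.
\end{lemma}

\begin{proof}
We may treat each component of $f$ separately. Let $j$ be a power of two with $\ell\le j<n$. Lemma \ref{twoscales} applies to $p=(L/16j)^d$ shifts of $X_j$, with the constant $v=Cj^{2-d}$. Integrate its conclusion over independent centred Gaussian variables $t_x$ of variance $1/(4v)$. This gives
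\[
 \pi_L\Big[\exp\Big(\frac1{8v}\sum_xX_j^2\circ\sh_x\Big)\Big]\le2^{p/2}.
\]
By \eqref{entropy} and the invariance of $Q$,
\[
 Q[X_j^2]\le8v\big(1+\lambda(16j)^d\big)\le C'(j^{2-d}+\lambda j^2).
\]
Take square roots and sum over $j$. Both resulting sums are geometric, since $d\ge3$.
\end{proof}

\begin{thm}\label{peierls}
For every symmetric $f$ and every $\delta>0$ there are $c>0$ and $n_0$ with the following property. For every power of two $n\ge n_0$, every periodic Gibbs measure $P$ and every finite $J\subset\Z^d$,
\[
 P[\text{all }b\in J\text{ are bad}]\le\exp\big(-c\,n^{d-2}|J|\big).
\]
\end{thm}

\begin{proof}
For $L\in16n\N$ let $E_{n,L}$ be the event, on the torus $\T_L$, that all $b\in4\Z^d$ are bad. We claim that there are $c>0$ and $n_0$ such that
\begin{equation}\label{dissem}
 \pi_L[E_{n,L}]\le\exp(-cn^{-2}L^d)\qquad(n\ge n_0,\ L\in16n\N).
\end{equation}
Suppose not. Then there are $n_i\to\infty$, $L_i\in16n_i\N$ and $\lambda_i$ with
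\[
 \pi_{L_i}[E_{n_i,L_i}]\ge\exp(-\lambda_iL_i^d),\qquad\lambda_in_i^2\to0 .
\]
Let $Q_i$ be the average over even shifts of $\pi_{L_i}[\,\cdot\mid E_{n_i,L_i}]$. By convexity, $H(Q_i,\pi_{L_i})\le\lambda_iL_i^d$. Along a subsequence, $Q_i$ converges locally to a periodic Gibbs measure $Q$, by Lemma \ref{limit}. For a fixed power of two $\ell$, Lemma \ref{scales} gives
\[
 \limsup_{i\to\infty}Q_i[\Delta_{n_i}]\le Q[\Delta_\ell]+C\ell^{1-d/2}.
\]
By Theorem \ref{phases}(ii) and (iii), the right-hand side tends to $0$ as $\ell\to\infty$. So $Q_i[\Delta_{n_i}]\to0$.

On the other hand, let $b$ be bad. By \eqref{lip}, the cube $2nb+V_{2n}$ contains at least $c_\delta n^d$ even sites $x$ with $\Delta_n\circ\sh_x>\delta/2$. These cubes are disjoint for $b\in4\Z^d$. On $E_{n,L}$ such sites therefore make up a fixed positive fraction of all even sites. So $Q_i[\Delta_{n_i}]$ is bounded away from $0$. This contradiction proves \eqref{dissem}.

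For large $n$, the event that $b$ is bad depends only on the cube $2nb+V_{4n}$. For $b\in4\Z^d$ these cubes have side $8n$ and tile the torus. Reflections in their faces map the events to one another, because $\Delta_n\circ\rho_l=\Delta_n$. Hence \eqref{chess} and \eqref{dissem} give
\[
 \pi_L[\text{all }b\in J\text{ are bad}]\le\exp\big(-c\,8^dn^{d-2}|J|\big)
\]
for every set $J$ of block indices of the torus that lies in $4\Z^d$. By shift invariance, the same holds in any coset of $4\Z^d$. An arbitrary $J$ has at least $4^{-d}|J|$ points in one coset. This proves the asserted bound for $\pi_L$.

Finally, apply Lemma \ref{transfer} to the indicator that all $b\in J$ are bad. Here $k$ is a multiple of $16n$ so large that the translates of $J$ by $(k/2n)\Z^d$ are disjoint.
\end{proof}

\section{Upper bound}\label{sec:upper}

The empirical field is $R_N(\w)=|V_N|^{-1}\sum_{x\in V_N}\delta_{\sh_x\w}$. For a local function $\phi$ put
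\[
 \phi^*=2^{-d}\sum_{u\in\{0,1\}^d}\phi_u .
\]
The shift average of a phase $P$ is then given by $\ov P[\phi]=P[\phi^*]$, and $R_N\to\ov P$ almost surely under $P$. Let $\C(P)$ be the connected component of $P$ in the compact space $\E$. Let $\mix\C(P)$ be the closed convex hull of $\{\ov Q:Q\in\C(P)\}$. If $\E$ is at most countable, then $\C(P)=\{P\}$ and $\mix\C(P)=\{\ov P\}$.

\begin{thm}\label{main}
Let $d\ge3$, let $U$ be regular, and let $P$ be a phase.
\begin{enumerate}
\item[(i)] For every open set $A\subset\mathcal M_1(\W)$ containing $\mix\C(P)$,
\[
 \limsup_{N\to\infty}\frac1{N^{d-1}}\log P[R_N\notin A]<0 .
\]
\item[(ii)] For every phase $Q\notin\C(P)$ there are $0<c<C<\infty$ such that
\[
 cN^{d-1}\le H_{V_N}(Q,P)\le CN^{d-1}
\]
for large $N$. Moreover, the rescaled relative information $N^{1-d}\log(dQ_{V_N}/dP_{V_N})$ lies in $[c,C]$ with $Q$-probability tending to $1$.
\end{enumerate}
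\end{thm}

\begin{rem}\label{lower}
A lower bound of the same order holds for every open set $A$ that contains a stationary Gibbs measure. Indeed, by Theorem \ref{phases}(ii) such a set contains a finite mixture $\sum_i\alpha_i\ov{Q_i}$ with $Q_i\in\E$. Cut the box into slabs of relative volumes $\alpha_i$, and take the product of the marginals of the $Q_i$ on these slabs. Under this product, $R_N\in A$ with probability tending to $1$. As in \eqref{density}, its density with respect to $P$ is at most $e^{CN^{d-1}}$. So $P[R_N\in A]\ge e^{-C'N^{d-1}}$. Together with Theorem \ref{main}(i) this proves \eqref{intro2}.

By the Markov property, $H_{V_N}(Q,P)$ equals the relative entropy on the outermost layer of $V_N$. Part (ii) thus says that the relative entropy per site along this surface stays bounded away from zero.
\end{rem}

\begin{rem}\label{capacity}
The averages $R_N[\phi]$ and $S_{\lfloor N/2\rfloor}\phi^*$ differ by $O(1/N)$. So Theorem \ref{phases}(iii) gives $P[R_N\notin A]\le e^{-cN^{d-2}}$ for large $N$ and every open $A\ni\ov P$, whatever $\C(P)$ is. This is the order expected for a broken continuous symmetry.
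\end{rem}

The proof of the theorem needs a geometric lemma. Two points of $\Z^d$ are \emph{$*$-adjacent} if their distance in the maximum norm is $1$. For a finite $*$-connected set $\gamma$, let $\ov\gamma$ be the union of $\gamma$ and the finite nearest-neighbour components of its complement. The \emph{exterior boundary} of $\gamma$ consists of the points outside $\ov\gamma$ that are $*$-adjacent to $\gamma$. It is nearest-neighbour connected \cite{DP,Tim}.

\begin{lemma}\label{count}
For every $\alpha\in(0,1)$ there is $\eps>0$ with the following property. Let the points of $\Z^d$ be declared good or bad at random, in such a way that all points of $J$ are bad with probability at most $\eps^{|J|}$, for every finite $J$. Then almost surely all bad $*$-clusters $\gamma$ are finite. Their filled union $\Hu=\bigcup\ov\gamma$ has these properties:
\begin{enumerate}
\item[(i)] any two points outside $\Hu$ are joined by a path of good points;
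\item[(ii)] $0\in\Hu$ with probability at most $\alpha$;
\item[(iii)] for large $k$, $|\Hu\cap V_k|>\alpha|V_k|$ with probability at most $2e^{-\alpha k^{d-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every axis-parallel line through a point of $\ov\gamma$ meets $\gamma$. The Loomis--Whitney inequality therefore gives $|\ov\gamma|\le|\gamma|^{d/(d-1)}$. There are at most $C^j$ $*$-connected sets $\gamma$ with $|\gamma|=j$ and $0\in\ov\gamma$. For small $\eps$, the clusters are thus finite, and
\begin{equation}\label{sum}
 \sum_{\gamma:\,0\in\ov\gamma}|\ov\gamma|\,(e\eps)^{|\gamma|}\le\alpha/2 .
\end{equation}
This also gives (ii).

For (i), take any path between the two points. If it meets a bad cluster $\gamma$, consider the point before its first visit to $\gamma$ and the point after its last visit. Both lie in the exterior boundary of $\gamma$, which is connected and consists of good points. Reroute the path through this boundary. Each such step reduces the number of bad points on the path.

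For (iii), consider the clusters with $\ov\gamma\cap V_k\ne\emptyset$. The probability that one of them has $|\gamma|>k^{d-1}$ is at most $|V_k|\sum_{j>k^{d-1}}(C\eps)^j$. For small $\eps$ and large $k$ this is at most $e^{-k^{d-1}}$. Let $Y$ be the sum of $|\ov\gamma|$ over those with $|\gamma|\le k^{d-1}$. These clusters satisfy $|\ov\gamma|/k\le|\gamma|$. Write $e^{Y/k}$ as the product of the factors
\[
 1+\big(e^{|\ov\gamma|/k}-1\big)\,1_{\{\gamma\text{ is a bad cluster}\}}
\]
and expand. Distinct clusters are disjoint. Using \eqref{sum}, we find that the expectation of $e^{Y/k}$ is at most
\[
 \exp\sum_\gamma\big(e^{|\ov\gamma|/k}-1\big)\eps^{|\gamma|}
 \le\exp\Big(\frac1k\sum_\gamma|\ov\gamma|\,(e\eps)^{|\gamma|}\Big)
 \le\exp\frac{\alpha|V_k|}{2k}.
\]
By Markov's inequality, $Y>\alpha|V_k|$ has probability at most $e^{-\alpha|V_k|/(2k)}\le e^{-\alpha k^{d-1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
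We prove both parts with one construction. For (ii) alone one may take $A=\mathcal M_1(\W)$.

\emph{Choice of the observables.} Since $\mix\C(P)$ is compact, there are a vector $\phi$ of local functions and $\eta>0$ such that
\begin{equation}\label{nbhd}
 \dist(\mu[\phi],G)<4\eta\ \Longrightarrow\ \mu\in A,\qquad
 \text{where }G=\{\nu[\phi]:\nu\in\mix\C(P)\}.
\end{equation}
The set $G$ is convex. In a compact metric space, every neighbourhood of a connected component contains a neighbourhood that is both open and closed. So we can split $\E$ into disjoint compact sets $\E_0\supset\C(P)$ and $\E_1$, in such a way that
\begin{equation}\label{close}
 \dist(\nu[\phi^*],G)<\eta\qquad(\nu\in\E_0).
\end{equation}
For part (ii) we also arrange that $Q\in\E_1$.

By compactness of $\E_0\times\E_1$, finitely many local functions separate $\E_0$ from $\E_1$. Take a symmetric vector $f$ containing them and the components of $\phi^*$. The compact sets $M_i=\{\nu[f]:\nu\in\E_i\}$, $i=0,1$, are disjoint, and their union is $M$. Fix $\delta<\eta$ with $3\delta<\dist(M_0,M_1)$, the distance being infinite if $\E_1$ is empty. Fix $\alpha<2^{-d-2}$ with $2^{d+2}\alpha\|\phi\|_\infty<\eta$.

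\emph{Labels.} Choose a power of two $n$ so large that three conditions hold:
\begin{itemize}
\item by Theorem \ref{peierls}, Lemma \ref{count} applies to the bad indices under every phase;
\item by \eqref{lip}, $|S_nf\circ\sh_{2e_l}-S_nf|<\delta$ for all $l$;
\item by Theorem \ref{phases}(iii), $\nu\big[|S_nf-\nu[f]|\le\delta\big]>1/2$ for every phase $\nu$.
\end{itemize}
If $b$ is good, the second condition forces all values $S_nf\circ\sh_x$, $x\in B_b$, to lie within $\delta$ of the same set $M_i$. We call this $i$ the \emph{label} of $b$. The blocks of adjacent indices $b,b'$ share the even site $n(b+b')$. So adjacent good indices have the same label.

By Lemma \ref{count}(i), all indices outside $\Hu$ carry one common label. Such indices exist almost surely, by Lemma \ref{count}(ii) and ergodicity. The common label is invariant under the shifts in $2n\Z^d$, so it is $P$-almost surely constant. If it were $1$, then $S_nf$ would lie within $\delta$ of $M_1$ with probability at least $1-\alpha$. This contradicts the third condition, because $P[f]\in M_0$. Hence the common label is $0$.

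Take $k=\lceil N/2n\rceil+1$. The blocks $B_b$, $b\in V_k$, cover the even sites of $V_N$, and each has $(n+1)^d\le(2n)^d$ points. Let $Z_N$ be the proportion of even $x\in V_N$ with $\dist(S_nf\circ\sh_x,M_0)>\delta$. For large $N$, the inequality $|\Hu\cap V_k|\le\alpha|V_k|$ implies $Z_N\le2^{d+1}\alpha$. Lemma \ref{count}(iii) gives $c_1>0$ such that
\begin{equation}\label{ZN}
 P[Z_N>2^{d+1}\alpha]\le e^{-c_1N^{d-1}}\qquad\text{for large }N.
\end{equation}

\emph{Part (i).} The vector $R_N[\phi]$ differs by $O(n/N)$ from the average of $S_n\phi^*\circ\sh_x$ over the even $x\in V_N$. By \eqref{close}, the terms not counted in $Z_N$ lie within $\delta+\eta<2\eta$ of $G$. The remaining terms lie within $2\|\phi\|_\infty$ of $G$. Since $G$ is convex, $Z_N\le2^{d+1}\alpha$ implies
\[
 \dist(R_N[\phi],G)\le2\eta+2^{d+2}\alpha\|\phi\|_\infty+O(n/N)<4\eta
\]
for large $N$. Now \eqref{nbhd} and \eqref{ZN} prove (i).

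\emph{Part (ii).} Let $F_N$ be the event that more than half of the even $x\in V_{\lfloor N/2\rfloor}$ satisfy $\dist(S_nf\circ\sh_x,M_1)\le\delta$. For large $N$ it depends only on $V_N$. Since $2^{d+1}\alpha<1/2$, \eqref{ZN} gives $P[F_N]\le e^{-c_2N^{d-1}}$. Under $Q$ the common label is $1$, and the same argument gives $Q[F_N]\to1$. Therefore
\[
 H_{V_N}(Q,P)\ge Q[F_N]\log\frac1{P[F_N]}-\log2\ge\frac{c_2}2N^{d-1}
\]
for large $N$. Furthermore,
\[
 Q\Big[F_N\cap\Big\{\frac{dQ_{V_N}}{dP_{V_N}}<e^{c_2N^{d-1}/2}\Big\}\Big]\le e^{c_2N^{d-1}/2}P[F_N]\longrightarrow0 .
\]
The two upper bounds in (ii) follow from \eqref{density}.
\end{proof}

We turn to the applications. Suppose that $\Upsilon$ is totally ordered and $U$ is attractive, and let $P^-$ and $P^+$ be the minimal and maximal phases. F\"ollmer and Ort \cite{FOrt} define a specific relative entropy $s(P^-,P^+)$ along hyperplanes. Their lower bound, recalled in \cite[Section 6]{Bre}, implies that
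\begin{equation}\label{FO}
 \liminf_{N\to\infty}\frac1{|\partial V_N|}\log P^+[R_N\in A]\ge-s(P^-,P^+)
 \qquad\text{for every open }A\ni P^- .
\end{equation}

\begin{cor}
Let $d\ge3$, let $U$ be regular and attractive, and let $\phi$ be an increasing function of $\w(0)$. Suppose that some $t$ with $P^-[\phi]<t<P^+[\phi]$ is not of the form $\ov Q[\phi]$ with $Q\in\E$. Then
\[
 P^+\big[R_N[\phi]\le t\big]\le e^{-cN^{d-1}}\quad\text{for large }N,\qquad\text{and}\qquad s(P^-,P^+)>0 .
\]
\end{cor}

\begin{proof}
The continuous function $Q\mapsto\ov Q[\phi]$ omits the value $t$. It therefore has a minimum larger than $t$ on the compact connected set $\C(P^+)$. Apply Theorem \ref{main}(i) to $\{\mu:\mu[\phi]>t\}$, and compare with \eqref{FO} for $\{\mu:\mu[\phi]<t\}$.
\end{proof}

The next result needs no attractivity. Its proof is the forbidden gap argument of \cite{KS,BK}, with the gap supplied by Theorem \ref{phases}(iv). For a function $\phi$ of $\w(0)$, let $U^h$ be the potential with $U_0$ replaced by $U_0-h\phi$.

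\begin{cor}
Let $d\ge3$ and let $U$ be regular. Suppose that the set $\{\ov Q[\phi]:Q\in\E\}$ has points on both sides of $t$ but does not contain $t$. Then for every $\eps>0$ and every symmetric nearest-neighbour potential $\widetilde U$ close enough to $U$, there is $h\in[-\eps,\eps]$ such that the phases of $\widetilde U^h$ have the same property.
\end{cor}

\begin{proof}
Regularity is an open condition. By Theorem \ref{phases}(iv) we may decrease $\eps$ so that no phase of $\widetilde U^h$ has $\ov Q[\phi]=t$, for $|h|\le\eps$ and $\widetilde U$ near $U$.

For a stationary Gibbs measure $\mu$ of $U^h$, the number $\mu[\phi]$ is a subgradient at $h$ of the pressure, which is convex \cite[Chapter 16]{Geo}. Hence all phases of $U^\eps$ have $\ov Q[\phi]>t$, and all phases of $U^{-\eps}$ have $\ov Q[\phi]<t$. By Theorem \ref{phases}(iv), this remains true for $\widetilde U^{\pm\eps}$ when $\widetilde U$ is near $U$.

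Consider the set of $h\in[-\eps,\eps]$ for which $\widetilde U^h$ has a phase above $t$, and the set for which it has a phase below $t$. Both are nonempty, and both are closed by Theorem \ref{phases}(iv). They cover the interval, so they intersect.
\end{proof}

We end with a first-order transition at which the gap can be verified although the number of states is small. Let $\sigma_x\in\R^q$ be the unit vector of the state at $x$ in the $q$-state Potts model, with bond energy $-\frac J{2d}\,\sigma_x\cdot\sigma_y$. Let $u=(1/q,\dots,1/q)$. Fix $q\ge3$. Biskup and Chayes \cite{BC} prove that, as $d\to\infty$, there are transition points
\[
 J_t(d)\longrightarrow J_*=2\,\frac{q-1}{q-2}\log(q-1)<q
\]
with the following property. The spontaneous magnetization is $o(1)$ just below $J_t$, and it is bounded away from $0$, uniformly in $d$, just above $J_t$. Taking limits from both sides and using Theorem \ref{phases}(iv), we obtain phases $P^{\rm dis}$ and $P^{\rm ord}$ at $J_t$. They satisfy $|P^{\rm dis}[\sigma_0]-u|=o(1)$ and $|P^{\rm ord}[\sigma_0]-u|\ge c_q>0$.

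\begin{cor}
For every $q\ge3$ and all sufficiently large $d$, the phases $P^{\rm dis}$ and $P^{\rm ord}$ lie in different components of $\E$. In particular, their relative entropies on $V_N$ are of exact order $N^{d-1}$.
\end{cor}

\begin{proof}
We extend the mean-field estimate of \cite{BC} to all phases. Let $Q$ be a phase at $J=J_t$. Gaussian domination on the torus \cite{FSS} and Lemma \ref{transfer} give
\[
 Q\Big[\exp\sum_{\langle x,y\rangle}g_{xy}\cdot(\sigma_x-\sigma_y)\Big]\le\exp\Big(\frac dJ\sum_{\langle x,y\rangle}|g_{xy}|^2\Big)
\]
for finitely supported $g$, where each bond is given one orientation. In particular, $v=Q[\sigma_x]$ does not depend on $x$.

Let $p_j$ be the law of simple random walk at time $j$, and put $Y_j=\sum_xp_j(x)\sigma_x$. Let $a=p_1+\dots+p_k$ and $g_{xy}=(a(x)-a(y))/2d$. Then
\[
 Y_1-Y_{k+1}=\sum_{\langle x,y\rangle}g_{xy}(\sigma_x-\sigma_y),\qquad
 \sum_{\langle x,y\rangle}g_{xy}^2\le\frac1{2d}\sum_{j\ge2}p_j(0).
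\]
Since $Q$ is mixing, $Y_{k+1}\to v$ in $L^2(Q)$. Expanding the exponential bound to second order gives
\[
 Q\big[|Y_1-v|^2\big]\le\frac qJ\sum_{j\ge2}p_j(0)=o(1)\qquad(d\to\infty).
\]

Put $\Theta(z)_i=e^{z_i}/\sum_je^{z_j}$. The Gibbs property at the origin reads $v=Q[\Theta(JY_1)]$. So $|v-\Theta(Jv)|=o(1)$, uniformly in $Q$. The map $v\mapsto\Theta(Jv)$ fixes $u$, and its derivative there has Euclidean norm $J/q$. As $J_*<q$, it is a strict contraction near $u$, uniformly for large $d$. For a small fixed $r_0<c_q$ and large $d$, no phase can therefore have $|v-u|=r_0$. This sphere separates $P^{\rm dis}$ from $P^{\rm ord}$, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{BC} M.~Biskup and L.~Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, \emph{Comm. Math. Phys.} 238 (2003).
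\bibitem{BK} M.~Biskup and R.~Koteck\'y, Forbidden gap argument for phase transitions proved by means of chessboard estimates, \emph{Comm. Math. Phys.} 264 (2006).
\bibitem{Bod} T.~Bodineau, The Wulff construction in three and more dimensions, \emph{Comm. Math. Phys.} 207 (1999).
\bibitem{Bre} J.~Brettschneider, Shannon--McMillan theorems for discrete random fields along curves and lower bounds for surface-order large deviations, \emph{Probab. Theory Related Fields} 142 (2008).
\bibitem{CP} R.~Cerf and \'A.~Pisztora, On the Wulff crystal in the Ising model, \emph{Ann. Probab.} 28 (2000).
\bibitem{Com} F.~Comets, Grandes d\'eviations pour des champs de Gibbs sur $\Z^d$, \emph{C. R. Acad. Sci. Paris S\'er. I} 303 (1986).
\bibitem{DP} J.-D.~Deuschel and \'A.~Pisztora, Surface order large deviations for high-density percolation, \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{DKS} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman, \emph{Wulff Construction: A Global Shape from Local Interaction}, Amer. Math. Soc., 1992.
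\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, \emph{Comm. Math. Phys.} 349 (2017).
\bibitem{DLS} F.~J.~Dyson, E.~H.~Lieb and B.~Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, \emph{J. Stat. Phys.} 18 (1978).
\bibitem{FOrey} H.~F\"ollmer and S.~Orey, Large deviations for the empirical field of a Gibbs measure, \emph{Ann. Probab.} 16 (1988).
\bibitem{FOrt} H.~F\"ollmer and M.~Ort, Large deviations and surface entropy for Markov fields, \emph{Ast\'erisque} 157--158 (1988), 173--190.
\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.
\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, Phase transitions and reflection positivity I, \emph{Comm. Math. Phys.} 62 (1978).
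\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{Geo} H.-O.~Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.
\bibitem{GKPPS} T.~S.~Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis and F.~Severo, Supercritical sharpness for the random cluster representation of real-valued spin models, arXiv:2608.18045.
\bibitem{GPPS} T.~S.~Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo, The supercritical phase of the $\varphi^4$ model is well behaved, arXiv:2501.05353.
\bibitem{HP} D.~Hadas and R.~Peled, Columnar order in random packings of $2\times2$ squares on the square lattice, preprint, 2022.
\bibitem{Iof} D.~Ioffe, Exact large deviation bounds up to $T_c$ for the Ising model in two dimensions, \emph{Probab. Theory Related Fields} 102 (1995).
\bibitem{KS} R.~Koteck\'y and S.~Shlosman, First-order phase transitions in large entropy lattice models, \emph{Comm. Math. Phys.} 83 (1982).
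\bibitem{LR} O.~E.~Lanford and D.~Ruelle, Observables at infinity and states with short range correlations in statistical mechanics, \emph{Comm. Math. Phys.} 13 (1969).
\bibitem{LP} J.~L.~Lebowitz and C.-E.~Pfister, Surface tension and phase coexistence, \emph{Phys. Rev. Lett.} 46 (1981).
\bibitem{Oll} S.~Olla, Large deviations for Gibbs random fields, \emph{Probab. Theory Related Fields} 77 (1988).
\bibitem{PS} S.~A.~Pirogov and Ya.~G.~Sinai, Phase diagrams of classical lattice systems, \emph{Theoret. and Math. Phys.} 25 (1975).
\bibitem{Pis} \'A.~Pisztora, Surface order large deviations for Ising, Potts and percolation models, \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{Sch} R.~H.~Schonmann, Second order large deviation estimates for ferromagnetic systems in the phase coexistence region, \emph{Comm. Math. Phys.} 112 (1987).
\bibitem{Tim} \'A.~Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} 141 (2013).
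\end{thebibliography}

\end{document}
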